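\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\s}{\sigma}

\begin{document}

\title[Standard monomials for trace identities]{Standard monomials for trace identities\\ on matrix algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An explicit monomial basis of the ring of invariants of $m$ matrices of size $n\times n$ is given, for all $m$ and $n$ and in every characteristic. The Cayley-Hamilton identities are shown to be a Gr\"obner basis of the ideal of all trace identities, with a squarefree initial ideal. Both results hold for arbitrary quivers, and they yield bases of trace rings and of the $SL_n$-character rings of free groups.
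\end{abstract}

\thanks{2020 {\em Math. Subj. Class.} Primary 16R30. Secondary 13A50, 13P10, 14M35, 16G20.}

\maketitle

\section{Introduction}

A trace identity of $n\times n$ matrices is a polynomial relation among the coefficients $\s_1(w)=\tr(w),\s_2(w),\dots$ of the characteristic polynomials of words $w$ in matrices $x_1,\dots,x_m$. The basic ones are obtained by expanding
\begin{equation}\label{e1}
\s_k(t_1w_1+\dots+t_rw_r)=0\quad\mbox{for $k>n$}
\end{equation}
in the scalars $t_i$. They are forms of the Cayley-Hamilton theorem, and we call them the {\em Cayley-Hamilton identities}. The functions $\s_k(w)$ generate the ring of invariants of $m$ matrices, and the Cayley-Hamilton identities generate the ideal of relations among them. In characteristic $0$ this goes back to Procesi \cite{Pro76} and Razmyslov \cite{Raz}, and in general it is due to Donkin \cite{Don92} and Zubkov \cite{Zub}. The book \cite{DCP} presents this theory.

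These theorems do not say which products of the $\s_k(w)$ are linearly independent, and they provide no normal form for an invariant. An answer is known for multilinear invariants, where a basis is indexed by the permutations with no decreasing subsequence of length $n+1$ (see \cite{BR}). This basis is not stable under renaming the variables, so it does not descend to invariants in which a variable is repeated. The whole ring has been described explicitly in small cases, such as $n=2$ \cite{Pro84} and two matrices of small size \cite{Ter,Dok}. In characteristic $0$ representation theory supplies bases for all $n$ and $m$ (see e.g.~\cite{BCK}), but their elements are sums over symmetric groups which depend on bases of Littlewood-Richardson multiplicity spaces. We know of no earlier description of a basis of monomials for general $n$ and $m$.

Our starting point is the paper \cite{BS} of Bre\v sar and \v Spenko. Using Gr\"obner bases, they showed that the nonstandard multilinear solutions of the basic functional identity on a matrix algebra come from the Cayley-Hamilton identity. They recall the theorem of Procesi and Razmyslov as a statement of the same kind, and its analogue for quasi-identities is known to fail \cite{BPS}. Here we find a Gr\"obner basis for the trace identities themselves, with no assumption of multilinearity and no restriction on the characteristic.

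The answer is easy to state. Let $u$ be a cyclic word which is not a proper power. From each gap between two adjacent letters of $u$ we can read an infinite word backwards and another one forwards. Two gaps, in the same cyclic word or in different ones, {\em cross} if their backward words and their forward words are in opposite lexicographic order. In a product of functions $\s_k(u)$, give each gap of $u$ the weight $k$, where $k$ is the largest index for which $\s_k(u)$ is a factor. The product is {\em standard} if every set of pairwise crossing gaps has total weight at most $n$. We prove that {\em the standard products form a basis of the ring of invariants}, and that every other product is reduced to them by Cayley-Hamilton identities with leading coefficient $\pm1$. In other words, the identities \eqref{e1} are a Gr\"obner basis. Zubkov's theorem, and Donkin's theorem over $\Z$, are consequences of this result and are not used in its proof.

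Several ideas behind the proof are old. Reducing a monomial along an antichain and covering the remaining monomials by chains is the method of Latyshev \cite{Lat} for polynomial identities, and the same combinatorics governs determinantal ideals \cite{Stu}. Sorting the gaps of cyclic words lexicographically is the basis of the Gessel-Reutenauer bijection \cite{GR}. Our counting functions are combinatorial forms of intersection numbers of curves, and Lemma \ref{taut} imitates the recovery of a multicurve from its weights on a train track \cite{PH}. The new difficulty is caused by repeated variables. Different gaps may then record the same crossing, and a Cayley-Hamilton identity applied at carelessly chosen gaps can create crossings instead of removing them. We overcome this with an exchange lemma, which shows that certain extremal choices always work.

Section \ref{s2} fixes the notation and defines standard monomials. In Section \ref{s3} we show that they span. Section \ref{s4}, which uses little from Section \ref{s3} besides the exchange lemma, proves their linear independence and arrives at the main result, Theorem \ref{main}. Its last two subsections contain applications to invariants and concomitants, and to character varieties.

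\section{Trace identities and standard monomials}\label{s2}

It costs nothing to work with quivers, and one application requires them. Let $\K$ be a nonzero commutative ring, let $Q$ be a finite quiver, and let a positive integer $n_v$ be given for each vertex $v$. The case of $m$ matrices is that of one vertex and $m$ loops. We identify the arrows with the numbers $1,\dots,m$, in any way, and compare them accordingly. Paths are written from left to right. A {\em necklace} is a closed path of positive length, taken up to rotation, which is not a proper power.

To an arrow $x$ from $v$ to $v'$ we attach a generic $n_v\times n_{v'}$ matrix $(x_{ij})$, and we let $C$ be the polynomial ring over $\K$ in all these entries. A closed path $w$ gives a square matrix $W$. The elements $\s_k(w)\in C$ defined by
$$\det(1-tW)=\sum_{k\ge0}(-t)^k\s_k(w)$$
do not change when $w$ is rotated. Let $P$ be the polynomial ring over $\K$ in indeterminates $s_k(u)$, where $k\ge 1$ and $u$ is a necklace, and let
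$$\ev:P\to C,\qquad s_k(u)\mapsto\s_k(u).$$
The elements of $\ker\ev$ are the {\em trace identities}. We set $s_0(u)=1$. For $d\geq 1$ we define $s_k(u^d)\in P$ by writing the elementary symmetric function $e_k(t_1^d,t_2^d,\dots)$ as an integral polynomial in the $e_j(t_1,t_2,\dots)$ and replacing $e_j$ by $s_j(u)$. Thus $s_k(w)$ is defined, and $\ev(s_k(w))=\s_k(w)$, for every closed path $w$ of positive length.

We need Amitsur's formula \cite{Ami}. For square matrices $Y_1,\dots,Y_r$ over a commutative ring it reads
$$\det\Big(1-\sum_{i=1}^r t_iY_i\Big)=\prod_{\gamma}\det\big(1-t^\gamma\,\gamma(Y_1,\dots,Y_r)\big),$$
where $\gamma$ runs over the necklaces in $r$ letters and $t^\gamma=\gamma(t_1,\dots,t_r)$. For closed paths $w_1,\dots,w_r$ of positive length at a vertex $v$, define $H_\alpha(w_1,\dots,w_r)\in P$ by
\begin{equation}\label{H}
\sum_{\alpha}H_\alpha(w_1,\dots,w_r)\,t_1^{\alpha_1}\cdots t_r^{\alpha_r}=\prod_\gamma\ \sum_{k\ge0}(-t^\gamma)^k s_k\big(\gamma(w_1,\dots,w_r)\big).
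\end{equation}
If $|\alpha|=\sum_i\alpha_i>n_v$, then $H_\alpha(w_1,\dots,w_r)$ is a trace identity by Amitsur's formula. These are the {\em Cayley-Hamilton identities}. For instance, $H_{(n,1)}(x,y)=\pm\sum_j(-1)^js_{n-j}(x)s_1(x^jy)$.

We now describe the combinatorics. A {\em line} at a vertex $v$ is a two-sided infinite path $p=\cdots p_{-2}p_{-1}|p_0p_1\cdots$ which passes through $v$ at the bar. Its {\em past} and its {\em future} are the sequences
$$p^-=p_{-1}p_{-2}\cdots,\qquad p^+=p_0p_1\cdots.$$
Sequences are compared lexicographically. For lines $p,q$ at the same vertex we write
\begin{align*}
p<q\quad&\mbox{if $p^-<q^-$ and $p^+<q^+$},\\
p\nwarrow q\quad&\mbox{if $p^-<q^-$ and $p^+>q^+$}.
\end{align*}
Both relations are transitive. We say that $p$ and $q$ {\em cross} if $p\nwarrow q$ or $q\nwarrow p$. The shift $T$ is given by $(Tp)_i=p_{i+1}$. The following two facts will be used constantly.
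\begin{itemize}
\item The sequences with a given beginning form an interval.
\item If the futures of $p$ and $q$ have the same first $d$ terms, then the pasts and the futures of $T^dp$ and $T^dq$ compare as those of $p$ and $q$ do.
\end{itemize}

A necklace of length $\ell$ has $\ell$ distinct periodic lines, which form an orbit of $T$. A periodic line is determined by its past, and also by its future. Hence two distinct periodic lines at the same vertex either cross or are comparable under $<$. A {\em crossing} at $v$ is a finite set of pairwise crossing periodic lines at $v$. It is totally ordered by $\nwarrow$. Its {\em last} element is the one with the largest past, or equivalently with the smallest future.

A {\em weight} is a finitely supported function $\omega$ from necklaces to nonnegative integers. We also regard it as a $T$-invariant function on periodic lines. We denote by $L(\omega)$ the finite set of lines on which it is positive, and we put $\omega(A)=\sum_{a\in A}\omega(a)$. The {\em width} of $\omega$ at $v$ is the maximum of $\omega(A)$ over all crossings $A$ at $v$.

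A monomial $M=s_{k_1}(u_1)\cdots s_{k_e}(u_e)$ of $P$ has two weights,
$$h_M(u)=\max\{k_i\mid u_i=u\},\qquad \mu_M(u)=\sum_{u_i=u}k_i,$$
where the maximum of the empty set is $0$. We call $M$ {\em standard} if the width of $h_M$ at each vertex $v$ is at most $n_v$.

\begin{example}
Let $Q$ have one vertex, and write $n=n_v$.

(a) The multilinear monomials in $x_1,\dots,x_m$ correspond to the permutations $\pi\in S_m$, the necklaces being the cycles of $\pi$. The lines are $\cdots x_i|x_{\pi(i)}\cdots$. So the monomial is standard if and only if $\pi$ has no decreasing subsequence of length $n+1$.

(b) Take two loops $x<y$. The lines of the necklaces $x$ and $y$ cross no line, and the two lines of $xy$ cross each other. Every other necklace contains a maximal block of $k\ge2$ equal letters, and the $k+1$ lines whose bar lies in this block or at its ends cross pairwise. For $n=2$ the standard monomials are therefore the monomials in the five classical generators $s_1(x),s_2(x),s_1(y),s_2(y),s_1(xy)$.

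(c) If the lines of $xxyyxy$ are listed by increasing future, then their pasts are in the relative order $5,6,2,3,4,1$. Thus $s_1(xxyyxy)$ is standard for $n\ge3$. For the lines of $xy$ and $xxyy$ together we get $6,5,3,4,2,1$. Thus $s_1(xy)s_1(xxyy)$ is standard only for $n\ge5$, although both factors are standard for $n=3$.
\end{example}

It will be convenient to realize weights by graphs. A {\em cycle system} is a finite disjoint union of oriented cycles whose edges are labeled by arrows so that each cycle spells a closed path of $Q$. Each node lies over a vertex of $Q$ and determines a periodic line. The {\em weight of the system} is the function $\mu$ that counts the nodes with a given line. Every weight arises in this way. For a path $w$ of positive length, the number of occurrences of $w$ in the system is
$$N_\mu(w)=\sum_{p^+\text{ begins with }w}\mu(p).$$
These numbers determine $\mu$, since $\mu(p)=N_\mu(p_0\cdots p_k)$ for all large $k$.

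\section{Straightening by the Cayley-Hamilton identities}\label{s3}

\subsection{Exchanging lines between two crossings}
Let $w$ be a path of length $d\ge1$. Let $A$ be a crossing at its initial vertex and $B$ a crossing at its final vertex. Put
$$A_w=\{a\in A\mid a_0\cdots a_{d-1}=w\},\qquad B_w=\{b\in B\mid b_{-d}\cdots b_{-1}=w\},$$
and
\begin{align*}
A^\circ&=\{a\in A_w\mid T^da<b\mbox{ for some }b\in B_w\},\\
B^\circ&=\{b\in B_w\mid T^da<b\mbox{ for some }a\in A_w\}.
\end{align*}

\begin{lemma}\label{exch}
Suppose that the last element of $A$ lies in $A_w$ and the last element of $B$ lies in $B_w$. Then
$$A'=(A\setminus A^\circ)\cup T^{-d}B^\circ\quad\mbox{and}\quad B'=(B\setminus B^\circ)\cup T^dA^\circ$$
are crossings, and $\omega(A')+\omega(B')=\omega(A)+\omega(B)$ for every weight $\omega$.
\end{lemma}

\begin{proof}
The sets $T^{-d}B^\circ$ and $T^dA^\circ$ are crossings. Let $p\in T^{-d}B^\circ$ and $a\in A\setminus A^\circ$. Since $p$ is greater than some element of the crossing $A$, we cannot have $a\ge p$. Neither can we have $a<p$. For $a\in A_w$ this follows from the definition of $A^\circ$. If $a\notin A_w$, then $a^+$ exceeds the future of the last element of $A$ and does not begin with $w$, so it exceeds $p^+$. Thus $a$ and $p$ cross.

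Now let $q\in T^dA^\circ$ and $b\in B\setminus B^\circ$. Since $q$ is smaller than some element of $B$, we cannot have $b\le q$. If $b\in B_w$, then $b>q$ is excluded by the definition of $B^\circ$. If $b\notin B_w$, then $b^-$ is smaller than the past of the last element of $B$ and differs from it within $d$ terms, so $b^-<q^-$. Thus $b$ and $q$ cross.

In particular both unions are disjoint, which gives the last assertion.
\end{proof}

\subsection{An order on weights}
A {\em probe} $z$ consists of a path $z_1\cdots z_l$ of length $l\ge0$, with vertices $v_0,\dots,v_l$, and of two numbers $z_0,z_{l+1}\in\{\frac12,\frac32,\dots,m+\frac12\}$. For $0\le i\le l$ we treat
$$z^{(i)}=z_0z_1\cdots z_i|z_{i+1}\cdots z_{l+1}$$
as a line at $v_i$ with a finite past and a finite future, and we put $Tz^{(i)}=z^{(i+1)}$ for $i<l$. As $z_0$ and $z_{l+1}$ are not arrows, every lexicographic comparison with a true line is decided, and is strict. For a weight $\mu$ we define
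\begin{equation}\label{I}
I_z(\mu)=\sum_{0\le i\le j\le l}\ \sum_{x<z_i,\ y>z_{j+1}}N_\mu(xz_{i+1}\cdots z_jy),
\end{equation}
where $x$ runs over the arrows ending at $v_i$ and $y$ over the arrows starting at $v_j$. This is an additive function of $\mu$. We write $\mu'\preceq\mu$ if $I_z(\mu')\le I_z(\mu)$ for all probes $z$.

\begin{lemma}\label{order}
The relation $\preceq$ is a partial order, and only finitely many weights lie below a given one.
\end{lemma}

\begin{proof}
We show by induction on $l\geq 0$ that the numbers $I_z(\mu)$ determine $N_\mu$ on the paths of length $l+2$. The terms of \eqref{I} with $(i,j)\ne(0,l)$ involve shorter paths of length at least $2$, so the term with $(i,j)=(0,l)$ is determined. Taking differences in $z_0$ and $z_{l+1}$ we isolate each $N_\mu(xz_1\cdots z_ly)$. Hence the $I_z(\mu)$ determine $\mu$, and $\preceq$ is a partial order. If $l=0$, $z_0=m+\frac12$ and $z_1=\frac12$, then $I_z(\mu)$ is the total weight of the lines at $v_0$. So $\mu'\preceq\mu$ implies $\sum_p\mu'(p)\le\sum_p\mu(p)$, which leaves finitely many possibilities for $\mu'$.
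\end{proof}

Let us interpret $I_z(\mu)$ in a cycle system of weight $\mu$. A {\em site} is a pair $(i,\nu)$, where $\nu$ is a node over $v_i$. If the edge $\nu\to\nu'$ is labeled $z_{i+1}$, we say that $(i+1,\nu')$ follows $(i,\nu)$. The sites are thereby partitioned into maximal sequences, which we call {\em runs}. Consider a run from $(i,\nu)$ to $(j,\nu')$. The edge entering $\nu$ has a label $x\ne z_i$, and the edge leaving $\nu'$ has a label $y\ne z_{j+1}$. The {\em type} of the run is the pair $(\epsilon^-,\epsilon^+)\in\{0,1\}^2$, where $\epsilon^-=1$ means $z_i>x$ and $\epsilon^+=1$ means $z_{j+1}>y$. If $(k,\nu'')$ is any site of the run and $p$ is the line of $\nu''$, then the types $(1,1)$, $(0,0)$, $(0,1)$, $(1,0)$ correspond to
\begin{equation}\label{types}
z^{(k)}>p,\qquad z^{(k)}<p,\qquad z^{(k)}\nwarrow p,\qquad p\nwarrow z^{(k)},
\end{equation}
respectively. By \eqref{I}, $I_z(\mu)$ is the number of runs of type $(1,0)$.

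Let $\theta$ be a function from the sites to $\{0,1\}$. To each run we attach the sequence that consists of $\epsilon^-$, the values of $\theta$ along the run, and $\epsilon^+$. We call $\theta$ {\em monotone} if all these sequences are monotone. Let $D(\theta)$ be the total number of places in these sequences at which $1$ is immediately followed by $0$. Then
\begin{equation}\label{D}
I_z(\mu)\le D(\theta),\quad\mbox{with equality if and only if $\theta$ is monotone.}
\end{equation}

\subsection{Choosing a crossing}\label{choose}
Let $\omega$ be a weight of positive width at $v$. Among the crossings $A\subseteq L(\omega)$ at $v$ with $\omega(A)$ maximal, we fix one for which the set
$$U(A)=\{p\in L(\omega)\mid p\ge a\mbox{ for some }a\in A\}$$
has the fewest elements. A line $z$ at $v$, which may come from a probe, is called {\em high} if $z>a$ for some $a\in A$.

\begin{lemma}\label{high}
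Let $c$ and $T^dc$ belong to $A$, where $d\ge1$. Let $z$ be a line at $v$ whose future begins with $w=c_0\cdots c_{d-1}$.
\begin{enumerate}
\item[(a)] If $z\nwarrow c$ and $z$ is high, then $T^dz$ is high.
\item[(b)] If $c\nwarrow z$ and $T^dz$ is high, then $z$ is high.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We apply Lemma \ref{exch} to the crossings
$$A_1=\{c\}\cup\{a\in A\mid a\nwarrow c\},\qquad B_1=\{T^dc\}\cup\{b\in A\mid b\nwarrow T^dc\}.$$
Here $c\notin A_1^\circ$ and $T^dc\notin B_1^\circ$, and these two lines are still the last elements of $A_1'$ and $B_1'$. Hence $\tilde A=(A\setminus A_1)\cup A_1'$ and $(A\setminus B_1)\cup B_1'$ are crossings in $L(\omega)$. Their weights add up to $2\omega(A)$, so both weights are maximal. The crossing $\tilde A$ is obtained from $A$ by removing $A_1^\circ$ and inserting lines which are strictly greater than elements of $A$. Therefore $U(\tilde A)\subseteq U(A)\setminus A_1^\circ$. The choice of $A$ forces $A_1^\circ=\varnothing$.

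Now let $z>a$ with $a\in A$. From $a^-<z^-<c^-$ we get $a\nwarrow c$. Then $c^+<a^+<z^+$, so $a^+$ begins with $w$. Consequently $T^da\nwarrow T^dc$ and $T^da<T^dz$. Since $\omega(A)$ is maximal, the line $T^da\in L(\omega)$ does not cross all elements of $A$. So there is $b\in A$ with $T^da<b$ or $T^da\ge b$. Suppose that $T^da<b$. Then $b^+>(T^dc)^+$, whence $b\in B_1$ and $(T^da)^-<b^-<(T^dc)^-$. This shows that $b\in(B_1)_w$, and so $a\in A_1^\circ$, a contradiction. Thus $T^dz>T^da\ge b$.

(b) Reverse all arrows and all lines. This interchanges pasts and futures and replaces $T$ by $T^{-1}$. It preserves $<$, crossings and the defining property of $A$, and it reverses $\nwarrow$. So (b) is (a) for the reversals of $T^dc$ and $T^dz$.
\end{proof}

\subsection{Reduction to standard monomials}
We keep $\omega$, $v$ and $A$ as above. Let $\mu$ be the weight which agrees with $\omega$ on the necklaces that have a line in $A$ and vanishes on all others. Put
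$$M_A=\prod_{\mu(u)>0}s_{\mu(u)}(u).$$
For $a\in A$ let $w(a)=a_0\cdots a_{d-1}$, where $d\ge1$ is minimal with $T^da\in A$. Let $w_1,\dots,w_r$ be the {\em distinct} paths among the $w(a)$, and let $\alpha_i=\sum_{w(a)=w_i}\omega(a)$. The $w_i$ are closed paths at $v$, and $|\alpha|=\omega(A)$.

\begin{proposition}\label{lead}
We have $H_\alpha(w_1,\dots,w_r)=\pm M_A+R$, where $R$ is an integral linear combination of monomials $M$ with $\mu_M\prec\mu$.
\end{proposition}

\begin{proof}
By \eqref{H}, $H_\alpha(w_1,\dots,w_r)$ is the sum of the terms
\begin{equation}\label{term}
\pm\prod_\gamma s_{\kappa(\gamma)}\big(\gamma(w_1,\dots,w_r)\big),
\end{equation}
where $\kappa$ runs over the multisets of necklaces in $r$ letters that contain the $i$-th letter $\alpha_i$ times in all. Let $\Sigma_\kappa$ be the cycle system which has $\kappa(\gamma)$ cycles spelling $\gamma(w_1,\dots,w_r)$ for each $\gamma$. We {\em mark} the $|\alpha|$ nodes at which the paths $w_i$ are joined. If $\mu_\kappa$ is the weight of $\Sigma_\kappa$, then every monomial $M$ in \eqref{term} has $\mu_M=\mu_\kappa$.

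Cutting a necklace $u$ with $\mu(u)>0$ at its lines in $A$, we write it as $\gamma_u(w_1,\dots,w_r)$. The cyclic word $\gamma_u$ is not a proper power because $u$ is not. Let $\kappa_0$ be the multiset that contains each $\gamma_u$ exactly $\mu(u)$ times. Its term \eqref{term} is $\pm M_A$. The system $\Sigma=\Sigma_{\kappa_0}$ has weight $\mu$, and its marked nodes are those whose line is in $A$. We have to prove that $\mu_\kappa\prec\mu$ for $\kappa\ne\kappa_0$.

Let $z$ be a probe. For a site $(i,\nu)$ of $\Sigma$ with $\nu$ marked, put $\theta(i,\nu)=1$ if $z^{(i)}$ is high and $\theta(i,\nu)=0$ otherwise. We examine these values using \eqref{types}. On a run of type $(1,1)$ they all equal $1$. On a run of type $(0,0)$ they all equal $0$, because no two elements of $A$ are comparable. By Lemma \ref{high} they are nondecreasing on a run of type $(0,1)$ and nonincreasing on a run of type $(1,0)$. Hence $\theta$ extends to a monotone function on all sites of $\Sigma$, and $D(\theta)=I_z(\mu)$ by \eqref{D}.

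The system $\Sigma_\kappa$ is obtained by cutting $\Sigma$ at the marked nodes and gluing the pieces together again. This identifies the edges of the two systems, and also their unmarked nodes. At a marked node the value $\theta(i,\nu)$ depends only on $i$. So $\theta$ carries over to a function $\theta_\kappa$ on the sites of $\Sigma_\kappa$, with the same values at the two ends of every edge. Each pair of adjacent terms in the sequence of a run comes from one edge and one index $i$: the edge enters the run, lies inside it, or leaves it. The pair is determined by $i$, the label of that edge and the values at its ends. Thus $D(\theta_\kappa)=D(\theta)$, and \eqref{D} gives
$$I_z(\mu_\kappa)\le D(\theta_\kappa)=I_z(\mu).$$
Hence $\mu_\kappa\preceq\mu$.

Suppose that $\mu_\kappa=\mu$. Then $\theta_\kappa$ is monotone for every probe. Let $p\in L(\omega)$ be the line of a marked node $\nu$ of $\Sigma_\kappa$. Choose $k$ so large that distinct lines of $L(\omega)$ differ within the first $k$ terms of their pasts, and also of their futures. Let $\overline z$ and $\underline z$ be the probes with the path $p_{-k}\cdots p_{k-1}$ whose two end numbers both equal $m+\frac12$, respectively $\frac12$. The run through $(k,\nu)$ has type $(1,1)$ for $\overline z$ and type $(0,0)$ for $\underline z$. By monotonicity $\overline z^{(k)}$ is high and $\underline z^{(k)}$ is not. But these two lines compare in the same way with every element of $L(\omega)$ other than $p$. Therefore $p\in A$.

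Now $\Sigma_\kappa$ has exactly $\mu(A)=|\alpha|$ nodes whose line is in $A$, so these are precisely its marked nodes. Since the $w_i$ are distinct, every $\gamma$ in $\kappa$ is then a power of some $\gamma_u$, and hence equal to it. Comparing weights we obtain $\kappa=\kappa_0$.
\end{proof}

\begin{theorem}\label{span}
Modulo the ideal generated by the Cayley-Hamilton identities, every nonstandard monomial $M$ is an integral linear combination of standard monomials $M'$ with $\mu_{M'}\prec\mu_M$.
\end{theorem}

\begin{proof}
Let $\omega=h_M$, let $v$ be a vertex at which its width exceeds $n_v$, and choose $A$ as in Subsection \ref{choose}. Then $M_A$ divides $M$, and the element $H_\alpha$ of Proposition \ref{lead} is a Cayley-Hamilton identity. Multiplying it by $M/M_A$ and using the additivity of the $I_z$, we express $M$ by monomials $M'$ with $\mu_{M'}\prec\mu_M$. Lemma \ref{order} allows us to conclude by induction.
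\end{proof}

\section{Linear independence of standard monomials}\label{s4}

We will detect a linear combination of standard monomials by one coefficient of its image in $C$. Let $\tilde Q$ be the quiver with the vertices $(v,i)$, $1\le i\le n_v$, which has an arrow $x_{ij}$ from $(v,i)$ to $(v',j)$ for each arrow $x$ from $v$ to $v'$. A cycle system $\Gamma$ for $\tilde Q$ is the same as a {\em colored} cycle system for $Q$, in which each node $\nu$ over $v$ has a color $c(\nu)\in\{1,\dots,n_v\}$. We denote by $\xi(\Gamma)\in C$ the product of the variables $x_{ij}$ on its edges.

\subsection{Taut colorings}
Let $\Gamma$ be a colored system, and let $\mu$ be its weight as a system for $Q$. Consider the ordered pairs $(\nu,\nu')$ of nodes over the same vertex of $Q$. If the edges leaving $\nu$ and $\nu'$ lie over the same arrow of $Q$, we let the pair of their endpoints follow $(\nu,\nu')$. In this way the pairs with equal lines in $Q$ are partitioned into {\em cyclic runs}, and the other pairs into {\em finite runs}.

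To each run we attach the sequence of the numbers $\sgn(c(\nu)-c(\nu'))$ along it. For a finite run we put $\sgn(x-x')$ in front of this sequence and $\sgn(y'-y)$ at its end. Here $x\ne x'$ are the arrows of $Q$ that enter the first pair, and $y\ne y'$ are those that leave the last pair. We call $\Gamma$ {\em taut} if the sequence of every finite run is monotone and the sequence of every cyclic run is constant.

The two ends of the sequence of a finite run differ exactly when the lines of its pairs are comparable. Counting such runs by their last pairs, we find that their number is
$$J(\mu)=2\sum_{p<q,\ p_0\ne q_0}\mu(p)\mu(q).$$
We also write $J(\Gamma)$ for $J(\mu)$.

\begin{lemma}\label{taut}
Let $\Gamma$ be taut, and let $\Gamma'$ be a colored system with $\xi(\Gamma')=\xi(\Gamma)$ and $J(\Gamma')\ge J(\Gamma)$. Then $\Gamma$ and $\Gamma'$ have the same weight as systems for $\tilde Q$.
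\end{lemma}

\begin{proof}
For a colored system, let $V$ be the sum of the absolute differences of adjacent terms in the sequences of all runs, the cyclic ones being read cyclically. Then $V\ge2J$, with equality if and only if the system is taut. We can also compute $V$ as a sum over ordered pairs of edges. A pair with the variables $x_{ij}$ and $x'_{i'j'}$ contributes $|\sgn(i-i')-\sgn(j-j')|$ if $x=x'$. If $x\ne x'$, it contributes $|\sgn(i-i')-\sgn(x'-x)|$ when $x$ and $x'$ start at the same vertex, and in addition $|\sgn(x-x')-\sgn(j-j')|$ when they end at the same vertex. So $V$ depends only on the monomial $\xi$. It follows that
$$2J(\Gamma')\le V(\Gamma')=V(\Gamma)=2J(\Gamma),$$
and hence $\Gamma'$ is taut too.

It remains to show that the weight of a taut system is determined by its monomial. At each vertex of $\tilde Q$, order the incoming arrows $x_{ij}$ lexicographically by $(x,i)$ and the outgoing arrows $x_{ij}$ lexicographically by $(x,-j)$. Let $\pi$ be a path in $\tilde Q$, possibly of length $0$. Suppose that $e\pi f$ and $e'\pi f'$ both occur in the system, where $e>e'$ and $f<f'$ are arrows. The two occurrences of $\pi$ then give consecutive terms $1,0,\dots,0,1$ in the sequence of a run, which contradicts tautness.

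Write $N$ for the number of occurrences of a path of $\tilde Q$. We have shown that the nonzero entries of the matrix $(N(e\pi f))_{e,f}$ form a chain in the product order. A nonnegative matrix with this property is determined by its row and column sums, because the sum of the entries with $e\le e_0$ and $f\le f_0$ equals
$$\min\Big(\sum_{e\le e_0}N(e\pi),\ \sum_{f\le f_0}N(\pi f)\Big).$$
By induction on the length, $N$ is determined by its values on arrows. These are the exponents in $\xi$.
\end{proof}

\subsection{Coloring by depth}
Let $\omega$ be a weight whose width at each vertex $v$ is at most $n_v$. The {\em depth} $\chi(p)$ of $p\in L(\omega)$ is the maximum of $\omega(A)$ over the crossings $A\subseteq L(\omega)$ with last element $p$. For a line $p$ at $v$ we have $\omega(p)\le\chi(p)\le n_v$. Appending a line to a crossing shows that
\begin{equation}\label{depth1}
p\nwarrow q\quad\Longrightarrow\quad\chi(p)\le\chi(q)-\omega(q).
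\end{equation}

\begin{lemma}\label{depth2}
If $p,q\in L(\omega)$ satisfy $p>q$ and $p_0=q_0$, then
$$\chi(Tp)-\chi(Tq)\le\chi(p)-\chi(q).$$
\end{lemma}

\begin{proof}
Let $A$ and $B$ be crossings that realize $\chi(q)$ and $\chi(Tp)$, and apply Lemma \ref{exch} with $w=p_0$. Since $Tq<Tp$, we have $q\in A^\circ$ and $Tp\in B^\circ$. Thus $p\in A'$ and $Tq\in B'$. All lines of $A$ and of $T^{-1}B^\circ$ have past at most $p^-$, so $p$ is the last element of $A'$. All lines of $B$ and of $TA^\circ$ have future at least $(Tq)^+$, so $Tq$ is the last element of $B'$. Therefore
\[\chi(p)+\chi(Tq)\ge\omega(A')+\omega(B')=\chi(q)+\chi(Tp).\qedhere\]
\end{proof}

For a necklace $u$ and $0\le r<\omega(u)$, color the node of $u$ with line $p$ by $\chi(p)-r$. This defines $\omega(u)$ distinct necklaces $\gamma(u,r)$ of $\tilde Q$, each of which goes once around $u$.

\begin{proposition}\label{can}
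Every system that consists of copies of the necklaces $\gamma(u,r)$ is taut.
\end{proposition}

\begin{proof}
Consider a pair of nodes with lines $p,q$ and colors $\chi(p)-r$, $\chi(q)-r'$. Along its run the numbers $r,r'$ and the relation between the two lines do not change. If $p=q$, the run is cyclic and the difference of the colors is constant. If $p\nwarrow q$, both ends of the sequence equal $-1$, and by \eqref{depth1} so do all other terms. If $p>q$, the sequence begins with $1$ and ends with $-1$, and the difference of the colors is nonincreasing by Lemma \ref{depth2}. Interchanging the two nodes changes the sign of the sequence, and this covers the remaining cases.
\end{proof}

\subsection{The basis theorem}
Let $S$ be the polynomial ring over $\K$ in indeterminates $t_\gamma$ indexed by the necklaces of $\tilde Q$. We view a monomial of $S$ as a colored system, so that distinct monomials have distinct weights for $\tilde Q$, and we extend $\xi$ to a homomorphism $S\to C$. For a necklace $u$ of $Q$ we have the Euler product
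\begin{equation}\label{euler}
\sum_{k\ge0}(-t)^k\s_k(u)=\prod_\gamma\big(1-t^{d(\gamma)}\xi(\gamma)\big),
\end{equation}
taken over the necklaces $\gamma$ of $\tilde Q$ that lie over a power $u^{d(\gamma)}$. It suffices to check this over $\mathbb Q$, where we may take logarithms. It then becomes the formula $\s_1(u^k)=\sum_{d(\gamma)\mid k}d(\gamma)\xi(\gamma)^{k/d(\gamma)}$, which is the expansion of a trace as a sum over closed walks.

Define a homomorphism $\Psi:P\to S$ by
$$\sum_{k\ge0}(-t)^k\Psi(s_k(u))=\prod_\gamma\big(1-t^{d(\gamma)}t_\gamma\big),$$
with $\gamma$ as in \eqref{euler}. Then $\ev=\xi\circ\Psi$. Moreover, every monomial in $\Psi(M)$ has weight $\mu_M$ as a system for $Q$.

\begin{proposition}\label{indep}
The images of the standard monomials in $C$ are linearly independent over $\K$.
\end{proposition}

\begin{proof}
Let $g\ne0$ be a linear combination of standard monomials. Among the monomials occurring in $g$ choose $M$ with $J(\mu_M)$ minimal. Put $\mu=\mu_M$ and $\omega=h_M$, and let $g_\mu$ be the part of $g$ formed by the monomials $M'$ with $\mu_{M'}=\mu$. Since $M$ is standard, the necklaces $\gamma(u,r)$ are defined for $\omega$.

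Let us set all variables of $S$ other than the $t_{\gamma(u,r)}$ equal to zero. Then $\Psi(s_k(u))$ becomes the $k$-th elementary symmetric function in the $\omega(u)$ variables $t_{\gamma(u,r)}$. These functions vanish for $k>\omega(u)$, and the remaining ones are algebraically independent over $\K$. As $M$ involves only the latter, $\Psi(g_\mu)$ does not become zero. So it contains a monomial $\Gamma$ in the $t_{\gamma(u,r)}$ with a coefficient $\beta\ne0$. The weight of $\Gamma$ for $Q$ is $\mu$, and hence $\beta$ is also its coefficient in $\Psi(g)$.

By Proposition \ref{can}, $\Gamma$ is taut. Every monomial $\Gamma'$ of $\Psi(g)$ satisfies $J(\Gamma')\ge J(\Gamma)$ by the choice of $M$. Lemma \ref{taut} therefore shows that $\xi(\Gamma')=\xi(\Gamma)$ only for $\Gamma'=\Gamma$. Thus the coefficient of $\xi(\Gamma)$ in $\ev(g)$ is $\beta$, and $\ev(g)\ne0$.
\end{proof}

Call a monomial order $<$ on $P$ {\em admissible} if $\mu_{M'}\prec\mu_M$ implies $M'<M$. To get one, enumerate the probes. Compare two monomials first by their degrees $\sum_p\mu_M(p)$, then by the first $I_z(\mu_M)$ in which they differ, and finally lexicographically. Our main result combines the two halves of the argument.

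\begin{theorem}\label{main}
Let $\K$ be any nonzero commutative ring, $Q$ any finite quiver, and $(n_v)$ any family of positive integers.
\begin{enumerate}
\item The images of the standard monomials form a $\K$-basis of the algebra generated by all $\s_k(w)$.
\item The Cayley-Hamilton identities generate the ideal of trace identities, and they form a Gr\"obner basis of it for every admissible order. The leading monomials of nonzero trace identities are exactly the nonstandard monomials. Each of these is divisible by a squarefree monomial which is, up to sign, the leading term of a Cayley-Hamilton identity.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) follows from Theorem \ref{span} and Proposition \ref{indep}.

Let $g\ne0$ be a trace identity. By Theorem \ref{span} we can replace each nonstandard monomial of $g$ by a combination of smaller standard monomials, modulo the Cayley-Hamilton identities. The result is zero by Proposition \ref{indep}. Hence $g$ lies in the ideal generated by these identities. Its leading monomial is nonstandard, since otherwise it would have survived.

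Conversely, a nonstandard monomial $M$ is divisible by the squarefree monomial $M_A$ from the proof of Theorem \ref{span}. By Proposition \ref{lead}, $\pm M_A$ is the leading term of a Cayley-Hamilton identity. Multiplying that identity by $M/M_A$ gives a trace identity with leading monomial $M$.
\end{proof}

\subsection{An application: Invariants and concomitants}
The group $G=\prod_vGL_{n_v}$ acts on $C$ by change of bases. If $\K$ is an algebraically closed field, then the ring of invariants $C^G$ is generated by the $\s_k(w)$. This is proved in \cite{Pro76,LBP} for characteristic $0$ and in \cite{Don92,Don94} in general.

\begin{corollary}\label{inv}
Over every algebraically closed field, the standard monomials give a basis of $C^G$. They also give a $\Z$-basis of the ring of complex invariants that have integer coefficients.
\end{corollary}

\begin{proof}
The first assertion is now Theorem \ref{main}\,(1). For the second we need it only in characteristic $0$. Let $f$ be an invariant with integer coefficients. We can write $Nf=\sum_Ma_M\ev(M)$ with standard $M$ and integers $a_M$, where $N\ge1$ is as small as possible. By Proposition \ref{indep} for $\K=\Z/\ell\Z$, a prime $\ell$ dividing $N$ would divide all $a_M$. Hence $N=1$.
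\end{proof}

\begin{remark}
Corollary \ref{inv} expresses the Hilbert series of $C^G$ as a count without signs. For $m$ matrices, Cauchy's formula shows that the invariants of multidegree $(d_1,\dots,d_m)$ have dimension $\sum(c^\nu_{\lambda^1,\dots,\lambda^m})^2$. This is a sum of squares of Littlewood-Richardson coefficients, taken over $\lambda^i\vdash d_i$ and over $\nu$ with at most $n$ rows. It therefore equals the number of standard monomials of this multidegree. For $d_1=\dots=d_m=1$ we recover Schensted's count of the permutations without long decreasing subsequences.
\end{remark}

We turn to identities with matrix values. Let $Q$ have one vertex and the loops $x_1,\dots,x_m$. The {\em trace ring} $\mathcal T\subseteq M_n(C)$ is the $\K$-algebra generated by the generic matrices $X_1,\dots,X_m$ and the scalars $\s_k(w)$. Adjoin one more loop $x_0$, at any place in the order.

\begin{corollary}
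The elements $\ev(M)\,w(X_1,\dots,X_m)$, where $w$ is a possibly empty word and $M$ is a monomial of $P$ such that $s_1(x_0w)M$ is standard, form a $\K$-basis of $\mathcal T$.
\end{corollary}

\begin{proof}
The monomials of degree one in $x_0$ are exactly the $s_1(x_0w)M$. The map $F\mapsto\tr(X_0F)$ is injective on $M_n(C)$, and it takes $\mathcal T$ onto the span of their images. As $\ev$ preserves the degree in $x_0$, the assertion follows from Theorem \ref{main}\,(1).
\end{proof}

In the same way, Theorem \ref{main}\,(2) shows that the leading word $w$ of an ordinary polynomial identity of generic matrices has $n+1$ pairwise crossing lines in $x_0w$. This condition is not sufficient, because straightening introduces traces. We do not obtain a basis of the algebra generated by the generic matrices alone.

\subsection{An application: Character varieties of free groups}
Let $F_r$ be the free group on $g_1,\dots,g_r$, where $r\ge2$. Its $SL_n$-character ring is the ring $\CC[SL_n^r]^{GL_n}$ of invariants under simultaneous conjugation. For $n=2$ it has a basis of products of traces, indexed by the multicurves without crossings on a surface \cite{PS}. For $n=3$ there is a basis of webs \cite{SW}. For general $n$ one has canonical bases that come from geometric representation theory (see \cite{GS}), and these are not defined as products of characters. Theorem \ref{main} gives a basis of products of the characters $\s_k$ for all $n$.

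Let $Q$ have the vertices $1,\dots,r-1$, with $n_v=n$ for all $v$. At the vertex $i$ we place a loop $a_i$ and an arrow $c_i$ to the vertex $i+1$, taken modulo $r-1$. We order the arrows so that all $a_i$ precede all $c_j$, and we put $c=c_1\cdots c_{r-1}$. The substitution
$$a_i\mapsto g_i,\qquad c_1,\dots,c_{r-2}\mapsto1,\qquad c_{r-1}\mapsto g_r$$
turns each necklace into a conjugacy class of $F_r$, and so each monomial of $P$ into an element of the character ring.

\begin{corollary}
The standard monomials which do not contain any of $s_n(a_1),\dots,s_n(a_{r-1})$, $s_n(c)$ give a basis of the $SL_n$-character ring of $F_r$.
\end{corollary}

\begin{proof}
At the vertex $i$, the line of $a_i$ has the smallest past and the smallest future, and the line of $c$ has the largest ones. These lines cross no line. Hence multiplying or dividing a monomial by $s_n(a_i)$ or $s_n(c)$ does not affect whether it is standard. By Corollary \ref{inv}, $C^G$ is a free module over the polynomial ring in the $r$ determinants $\delta_i=\s_n(a_i)$, $\delta_r=\s_n(c)$, and the monomials in the statement give a basis of this module.

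Let $Z$ be the variety of representations of $Q$ with $\delta_1=\dots=\delta_r=1$. The map $(\delta_1,\dots,\delta_r)$ is a submersion along $Z$, so the $\delta_i-1$ generate the ideal of $Z$. Since $G$ is reductive, $\CC[Z]^G=C^G/(\delta_1-1,\dots,\delta_r-1)$, and this ring has the stated basis. Finally, all arrows are invertible on $Z$. So there is a unique change of bases at the vertices $2,\dots,r-1$ which turns $c_1,\dots,c_{r-2}$ into identity matrices. This identifies $\CC[Z]^G$ with $\CC[SL_n^r]^{GL_n}$ through the above substitution.
\end{proof}

\end{document}
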